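\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Vbar}{\overline{V}_R}
\newcommand{\VQ}{V_{QF}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{cor}{Corollary}

\begin{document}
\title[Global minimality of the corrected renormalized volume]{\textbf{Global minimality of the corrected renormalized volume}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider geometrically finite hyperbolic 3-manifolds with quasi-Fuchsian boundary groups, rank-1 cusps allowed. We show that the renormalized volume exceeds its infimum by at least half the renormalized volume of the quasi-Fuchsian covers associated to the boundary. The factor one half is optimal, and we determine when equality holds. In particular, the geodesic class of an acylindrical manifold is the unique global minimum of the corrected renormalized volume. We also show that the skinning map never increases renormalized volume.
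\end{abstract}
\maketitle

\section{Introduction}
The renormalized volume $V_R$ of a geometrically finite hyperbolic 3-manifold $M$ is a function on the Teichm\"uller space of its conformal boundary \cite{KS,GMR}. For acylindrical $M$, possibly with rank-1 cusps, Vargas Pallete \cite{VP15} proved that the geodesic class is its only critical point and that the Hessian there is positive definite. He also studied Agol's corrected renormalized volume $\Vbar$, which is additive under gluing. He showed, in the absence of cusps, that the geodesic class is a local minimum of $\Vbar$, and posed the problem of showing that it is the global minimum. We solve this problem, and we do not need $M$ to be acylindrical. If $S_i$ are the components of $\partial M$ and $\sigma$ is the skinning map, we prove that every conformal class $c$ satisfies
\begin{equation}\label{eq:main}
V_R(M,c)\ \geq\ \inf V_R(M,\cdot)+\frac12\sum_i V_R\big(S_i\times[0,1],(c_i,\sigma_i(c))\big).
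\end{equation}
Equality holds exactly for interval bundles and at the geodesic class of an acylindrical manifold.

Section \ref{sec:review} fixes the setting. Sections \ref{sec:forms} and \ref{sec:det} write $V_R$ as a determinant on the harmonic forms of the region of discontinuity. In Section \ref{sec:convex} we extend $V_R$ to a globally convex function on a cone of positive operators and prove \eqref{eq:main} for acylindrical manifolds (Theorem \ref{thm:acyl}). Section \ref{sec:annuli} deals with essential annuli. Section \ref{sec:corrected} contains the general statement (Theorem \ref{thm:general}), the monotonicity of $V_R$ under $\sigma$, and the optimality of the factor $\frac12$.

Positivity of the Hessian for convex co-compact manifolds is also due to Moroianu \cite{Mor}. That the geodesic class minimizes $V_R$ itself was proved by Vargas Pallete \cite{VP16,VP17} and by Bridgeman, Brock and Bromberg \cite{BBB19}, who computed $\inf V_R$ for all convex co-compact manifolds with incompressible boundary. Later work bounds $V_R-\inf V_R$ from below in terms of Weil--Petersson distance, with constants depending on the boundary \cite{BBB23}, and proves convergence of the gradient flow \cite{BBVP}. These results do not give \eqref{eq:main}, in which the exact constant is what matters for gluing.

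The link between determinants and the Schwarzian derivative goes back to Schiffer \cite{BS,Sch}. Takhtajan and Teo \cite{TT} used it for Weil--Petersson quasicircles, and Luo \cite{Luo} for a renormalized volume of finitely connected domains. We use an equivariant version, with the determinant of Fuglede and Kadison \cite{FK} in place of the Fredholm determinant. The map from Teichm\"uller space to positive operators is a form of the period map of Nag and Sullivan \cite{NS}. The test operator in Lemma \ref{lem:step} is one step of Sinkhorn's scaling, in the operator form of Gurvits \cite{Gur}. The main observation of this paper is that the gain guaranteed by that step is exactly Agol's correction term.

\section{Review of renormalized volume and the skinning map}\label{sec:review}

Throughout, $M=\mathbb{H}^3/\Gamma$, where $\Gamma$ is a torsion-free geometrically finite Kleinian group with region of discontinuity $\Omega\neq\emptyset$. \emph{We always assume that the stabilizer $\Gamma_U$ of each component $U$ of $\Omega$ is quasi-Fuchsian}, with components $U$ and $U^*=\Chat\setminus\overline U$. This says that the conformal boundary $\partial M=\Omega/\Gamma=\bigcup_i S_i$ is incompressible and has no accidental parabolics. It is the condition under which the right side of \eqref{eq:main} is defined. The limit set has measure zero by Ahlfors' theorem. We place $\infty$ in the limit set, and we denote by $F$ a fundamental domain for $\Gamma$ in $\Omega$. Integrals over subsets of $\C$ are with respect to Lebesgue measure, and $da$ is hyperbolic area. See \cite{MT} for the standard facts about Kleinian groups that we use.

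The quasiconformal conjugates $\Gamma_c$ of $\Gamma$ are parametrized by $c\in\T=\T(\partial M)$. A \emph{deformation} $w\colon c\to c'$ is a quasiconformal homeomorphism of $\Chat$ that conjugates $\Gamma_c$ to $\Gamma_{c'}$ and respects the markings. Tangent vectors to $\T$ are represented by invariant Beltrami differentials $\mu$, and $\|\mu\|_{WP}$ is the $L^2(\partial M,da)$ norm of the harmonic representative.

We normalize $V_R$ as in \cite{VP15}, so that it vanishes on Fuchsian manifolds. Let $g$ be the function on $\Omega$ that maps each component conformally onto the unit disk, and let $\mathcal{S}g$ be its Schwarzian derivative. The first variation of $V_R$ is
\begin{equation}\label{eq:var}
DV_R(\mu)=-\Re\int_F\mu\,\mathcal{S}g .
\end{equation}
See \cite{KS}, and \cite[Theorem 2]{GMR} for rank-1 cusps. In \cite{BBB19} the formula is written with the Schwarzian of $g^{-1}$, which accounts for the opposite sign there.

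If $U$ covers $S_i$, then $\sigma_i(c)$ is the marked surface $U^*/\Gamma_U$ with its orientation reversed. In this way the skinning map $\sigma=(\sigma_i)$ is a self-map of $\T$.

\begin{defi}[Agol, see \cite{VP15}]
The corrected renormalized volume is
\[
\Vbar(c)=V_R(c)-\tfrac12\VQ(c),\qquad\text{where}\quad \VQ(c)=\sum_iV_R\big(S_i\times[0,1],(c_i,\sigma_i(c))\big).
\]
\end{defi}

The manifold $M$ is an \emph{interval bundle} when $\Omega$ has two components. It is \emph{acylindrical} when no loxodromic element preserves two components of $\Omega$. In the acylindrical case there is, by Thurston's theorem, a unique $c_0\in\T$ for which all the components are round disks, called the \emph{geodesic class}. It is fixed by $\sigma$, and $\|d\sigma\|<1$ in the Teichm\"uller metric at every point \cite{McM}.

\section{Harmonic forms on the region of discontinuity}\label{sec:forms}

We first recall some facts about Hilbert $\Gamma$-modules of finite von Neumann dimension (\cite{FK}, \cite[Chapters 1 and 3]{Luck}). All operators between them are taken bounded and equivariant. Endomorphisms have a positive faithful trace $\tau$, and $\tau(RT)=\tau(TR)$ also for maps between different modules. Put $\|b\|_2=\tau(b^*b)^{1/2}$. For an isomorphism $T$ put $\delta(T)=\tau(\log T^*T)$, which is twice the logarithm of the Fuglede--Kadison determinant. Then
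\begin{equation}\label{eq:FK}
\delta(T'T)=\delta(T')+\delta(T),\qquad \delta(T^*)=\delta(T),\qquad \frac{d}{dt}\tau(\psi(b_t))=\tau(\psi'(b_t)\dot b_t),
\end{equation}
where $b_t$ is a norm-differentiable path of positive invertible operators and $\psi$ is real analytic on $(0,\infty)$.

Write a complex 1-form $u\,dz+v\,d\bar z$ on $\Chat$ as $(u,v)$, with the conformally invariant squared norm $\int|u|^2+|v|^2$. Since the limit set has measure zero, $L^2$ forms on $\Chat$ and on $\Omega$ are the same thing. Consider the closed subspaces
\[
\E=\{df: f\in W^{1,2}(\Chat)\},\qquad \E_0=\overline{dC_c^\infty(\Omega)},\qquad \Hc=\bigoplus_U\Hc(U),\qquad L=\E\cap\Hc,
\]
where $\Hc(U)$ consists of the $L^2$ forms on $U$ with $u$ and $\bar v$ holomorphic. By Weyl's lemma the closed $L^2$ forms on $\Omega$ are the orthogonal sum $\E_0\oplus\Hc$. Hence $\E=\E_0\oplus L$.

Let $k(\zeta,z)=k_z(\zeta)$ be the Bergman kernel of $\Omega$. It vanishes when $z$ and $\zeta$ lie in different components, and $k(z,z)\,dx\,dy=da/4\pi$. As $\Gamma$ acts freely on $\Omega$, the space $\Hc$ is a Hilbert $\Gamma$-module, with trace
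\begin{equation}\label{eq:trace}
\tau(b)=\int_F\langle b(k_z,0),(k_z,0)\rangle+\langle b(0,\bar k_z),(0,\bar k_z)\rangle .
\end{equation}
Its dimension is $\tau(1)=|\chi(\partial M)|$, which is finite also when there are cusps.

Call an operator on $\Hc$ \emph{diagonal} if it preserves every $\Hc(U)$. Let $p$ be the orthogonal projection of $\Hc$ onto $L$. Let $q_U$ be the compression of $p$ to $\Hc(U)$, and let $q=\bigoplus_Uq_U$ be the diagonal part of $p$. By \eqref{eq:trace},
\begin{equation}\label{eq:pq}
\tau(pb)=\tau(qb)\qquad\text{for every diagonal } b.
\end{equation}
Note that $q_U$ is also the compression to $\Hc(U)$ of the projection onto $\E$, so it depends only on the domain $U$. It is described by the kernel of Bergman and Schiffer \cite{BS},
\[
l(z,\zeta)=\frac1\pi\left(\frac{g'(z)g'(\zeta)}{(g(z)-g(\zeta))^2}-\frac1{(z-\zeta)^2}\right),\qquad z,\zeta\in U.
\]
This kernel is holomorphic on $U\times U$, the form $l\,dz\,d\zeta$ is M\"obius invariant, and $l(z,z)=\mathcal{S}g(z)/6\pi$. We set $l=0$ for points in different components. For $z\in U$, let $K$ be the image of $\Chat\setminus U$ under a M\"obius map sending $z$ to $\infty$, and put
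\[
\kappa_U(z)=1-\frac{\operatorname{area}(K)}{\pi\operatorname{cap}(K)^2},
\]
where $\operatorname{cap}$ is logarithmic capacity. This defines a function $\kappa$ on $\partial M$.

\begin{lem}\label{lem:q}
With respect to the splitting $(u,v)$ we have
\[
q=\frac12\begin{pmatrix}1&G\\G^*&1\end{pmatrix},\qquad Gv(z)=\int_\Omega l(z,\cdot)\,v,\qquad \int_\Omega|l(z,\cdot)|^2=\kappa(z)k(z,z),
\]
and $0\le\kappa\le1$. Consequently $q_U=\frac12$ if and only if $U$ is a round disk, and
\begin{equation}\label{eq:qnorm}
\tau(p)=\tau(q)=\tfrac12\tau(1),\qquad \big\|q-\tfrac12\big\|_2^2=\frac1{8\pi}\int_{\partial M}\kappa\,da .
\end{equation}
\end{lem}

\begin{proof}
To compute the norm of $l(z,\cdot)$, move $z$ to $\infty$ and scale so that $U$ is the image of $\{|\omega|>1\}$ under $f(\omega)=\omega+\sum_{n\ge0}b_n\omega^{-n}$. By invariance,
\[
\frac{1}{k(z,z)}\int_U|l(z,\cdot)|^2=\frac1\pi\int_{|\omega|>1}|1-f'|^2=\sum_n n|b_n|^2 .
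\]
By the area theorem this equals $\kappa_U(z)$ and lies in $[0,1]$.

The space $\E$ is the graph $\{(Bv,v)\}$ of the Beurling transform $B$, which is unitary and has principal value kernel $-1/\pi(z-\zeta)^2$. So the projection onto $\E$ is $\frac12\left(\begin{smallmatrix}1&B\\B^*&1\end{smallmatrix}\right)$. The function equal to $\bar\omega^{n+1}$ in the unit disk and to $\omega^{-n-1}$ outside shows that the Beurling transform of an antiholomorphic $L^2$ function on the disk vanishes in the disk. Changing variables by $g$, we see that the principal value kernel $g'(z)g'(\zeta)/(g(z)-g(\zeta))^2$ annihilates antiholomorphic $L^2$ functions $v$ on $U$. For such $v$ we get $Bv=Gv$ on $U$, which is the formula for $q$.

Finally, $l$ vanishes on $U\times U$ exactly when $g|_U$ is M\"obius, and $\|q-\frac12\|_2^2=\frac12\tau(GG^*)=\frac12\int_F\kappa(z)k(z,z)$.
\end{proof}

Let $h\colon U\to U'$ be a quasiconformal homeomorphism of either orientation. Push-forward by $h$ is an isomorphism on $L^2$ forms. It preserves closed forms, and it preserves the closure of $dC_c^\infty$. It therefore induces an isomorphism of the quotients, $T_h\colon\Hc(U)\to\Hc(U')$, whose norm is bounded in terms of the dilatation. We have $T_{h'h}=T_{h'}T_h$, and $T_h$ is unitary if $h$ is conformal or anticonformal. A deformation $w\colon c\to c'$ thus gives an equivariant isomorphism $T_w\colon\Hc\to\Hc'$ that respects the decomposition into components. Since $w$ preserves $\E$, we have $T_wL=L'$.

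Let $\Pi$ be the orthogonal projection of $L^2$ forms onto $\Hc$. For an invariant Beltrami differential $\mu$ define the diagonal self-adjoint operator
\[
m_\mu(u,v)=-2\,\Pi(\bar\mu v,\mu u).
\]

\begin{lem}\label{lem:m}
Let $w_t$ be deformations of $c$ with Beltrami coefficients $t\mu+o(t)$ in $L^\infty$. Then $T_{w_t}^*T_{w_t}=1+tm_\mu+o(t)$ in operator norm. Moreover
\[
3\pi\,\tau(pm_\mu)=DV_R(\mu),\qquad \|m_\mu\|_2\le\|\mu\|_{WP}.
\]
\end{lem}

\begin{proof}
Let $w$ have Beltrami coefficient $\nu$, and write $\alpha=u'(dz+\nu\,d\bar z)+v'(d\bar z+\bar\nu\,dz)$. Then $\|w_*\alpha\|^2=\int(|u'|^2+|v'|^2)(1-|\nu|^2)$. Solving for $u',v'$ gives $\|(w_t)_*\alpha\|^2=\langle A_t\alpha,\alpha\rangle$, where
\[
A_t(u,v)=(u,v)-2t(\bar\mu v,\mu u)+o(t)
\]
in operator norm. For $\alpha\in\Hc$, the number $\|T_{w_t}\alpha\|^2$ is the minimum of $\langle A_t(\alpha+e),\alpha+e\rangle$ over $e\in\E_0$. As $\alpha\perp\E_0$, the minimizer has norm $O(t)\|\alpha\|$, and the minimum is $\langle A_t\alpha,\alpha\rangle+O(t^2)\|\alpha\|^2$. This proves the first claim.

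By \eqref{eq:trace}, \eqref{eq:pq} and Lemma \ref{lem:q},
\[
\tau(pm_\mu)=-2\Re\int_{z\in F}\int_{\zeta\in\Omega}l(z,\zeta)\mu(\zeta)k(\zeta,z).
\]
The integral converges absolutely, by Cauchy--Schwarz and $\kappa\le1$. The integrand is a density invariant under the diagonal action of $\Gamma$, so we may replace the fundamental domain $F\times\Omega$ by $\Omega\times F$. Integrating first in $z$ and using the reproducing property, we get $-2\Re\int_F\mu(\zeta)l(\zeta,\zeta)$. By \eqref{eq:var} this is $DV_R(\mu)/3\pi$.

The same exchange of fundamental domains gives
\[
\tau(m_\mu^2)\le4\,\tau(\Pi|\mu|^2\Pi)=8\int_F|\mu(\zeta)|^2k(\zeta,\zeta)=\frac2\pi\int_{\partial M}|\mu|^2da .
\]
The operator $m_\mu$ is determined by the numbers $\int_\Omega\mu\,u\bar v$ with $(u,v)\in\Hc$. Each of them is the pairing of $\mu$ with the Poincar\'e series of the integrable holomorphic quadratic differential $u\bar v\,dz^2$. So $m_\mu$ does not change when $\mu$ is replaced by its harmonic representative, and the last inequality follows.
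\end{proof}

\section{Renormalized volume as a determinant}\label{sec:det}

\begin{prop}\label{prop:det}
For every deformation $w\colon c\to c'$,
\[
V_R(c')-V_R(c)=3\pi\,\delta(T_w|_L).
\]
The restriction of $T_w$ to the forms lying over any one $S_i$ has $\delta=0$, and so $\delta(T_w)=0$.
\end{prop}

\begin{proof}
Let $\mu$ be the Beltrami coefficient of $w$, and let $w_t\colon c\to c_t$ have coefficient $t\mu$. The map $w_{t+s}w_t^{-1}$ has coefficient $s\nu_t+o(s)$, where $\nu_t$ represents $\dot c_t$. By \eqref{eq:FK} and Lemma \ref{lem:m} applied at $c_t$,
\[
3\pi\frac{d}{dt}\delta(T_{w_t}|_L)=3\pi\,\tau(p_tm_{\nu_t})=\frac d{dt}V_R(c_t).
\]
Integrate over $[0,1]$. For the second claim, the corresponding derivative is the trace of the part of $m_{\nu_t}$ lying over $S_i$. It vanishes by \eqref{eq:trace}, because $m_{\nu_t}$ exchanges holomorphic and antiholomorphic forms.
\end{proof}

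Applying this to quasi-Fuchsian groups, we find that $q$ determines both the correction term and the skinning map.

\begin{prop}\label{prop:qf}
The operator $q$ is invertible, and the following hold.
\begin{enumerate}
\item[(a)] $\VQ(c)=-3\pi\,\tau(\log2q)\geq 0$.
\item[(b)] There is a deformation $w\colon c\to\sigma(c)$ with $T_w^*T_w=q^{-1}-1$.
\item[(c)] If $w\colon c\to c'$ is a deformation and $T_w$ is unitary, then $c'=c$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a component $U$. We apply the previous constructions to the quasi-Fuchsian group $\Gamma_U$, obtaining a subspace $L_U\subset\Hc(U)\oplus\Hc(U^*)$. Let $R\colon L_U\to\Hc(U)$ be the first projection. The block $q_U$ is the same for $\Gamma_U$ as for $\Gamma$, so $q_U=RR^*$.

Let $\phi$ be a quasiconformal map that conjugates a Fuchsian group to $\Gamma_U$ and sends the half-planes $H^+,H^-$ to $U,U^*$. Let $j(z)=\bar z$. A function of finite energy on $H^+$ has an even extension of finite energy to $\Chat$, so the forms $(\alpha,j_*\alpha)$ with $\alpha\in\Hc(H^+)$ lie in $\E$. The forms $(\alpha,-j_*\alpha)$ are Hodge duals of such forms, so they are orthogonal to $\E$. Hence the space $L_0$ of the Fuchsian group is the graph of $j_*$. In particular $\sqrt2R_0$ is unitary, where $R_0\colon L_0\to\Hc(H^+)$ is the first projection.

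It follows that $L_U=T_\phi L_0$ is the graph of $T_r$, where $r=\phi j\phi^{-1}\colon U\to U^*$. Thus $R$ is invertible and
\begin{equation}\label{eq:graph}
q_U^{-1}=(R^{-1})^*R^{-1}=1+T_r^*T_r.
\end{equation}
There are finitely many orbits of components, so $q$ is invertible.

For (a), we have $\sqrt2R\circ T_\phi|_{L_0}=T_\phi|_{\Hc(H^+)}\circ\sqrt2R_0$. The right side has $\delta=0$ by Proposition \ref{prop:det}. With traces taken for $\Gamma_U$, the same proposition gives
\[
V_R(\mathbb{H}^3/\Gamma_U)=3\pi\,\delta(T_\phi|_{L_0})=-3\pi\,\delta(\sqrt2R)=-3\pi\,\tau(\log2q_U).
\]
Choose one $U$ over each $S_i$, and let $F$ be a union of fundamental domains for the groups $\Gamma_U$ in these components. Summing over $i$ and using \eqref{eq:trace} gives the formula. Its sign follows from $\tau(\log 2q)\le\tau(2q-1)=0$.

For (b), pull back the conformal structure of $U^*$ to $U$ by $r$, for each chosen $U$. Extend it $\Gamma$-invariantly and let $w$ solve the Beltrami equation. Then $w$ is a deformation from $c$ to $\sigma(c)$, and $wr^{-1}$ is anticonformal on $U^*$. So $T_w^*T_w=T_r^*T_r$ on $\Hc(U)$, and \eqref{eq:graph} applies.

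For (c), let $f\colon H^+\to U$ be conformal. Deform the Fuchsian group $f^{-1}\Gamma_Uf$ by a map $\phi$ that has the Beltrami coefficient of $wf$ on $H^+$ and is conformal on $H^-$. The resulting group has conformal boundary $(c_i',c_i)$. The operator $T_\phi$ is unitary, so it conjugates the projection $p$ of the Fuchsian group to that of the new group. It respects components, so it also conjugates their diagonal parts. By Lemma \ref{lem:q}, $\phi(H^+)$ is a round disk. The new group is therefore Fuchsian, and $c_i'=c_i$.
\end{proof}

\section{Global convexity and the geodesic class}\label{sec:convex}

Let $\mathcal{C}_c$ be the cone of positive invertible diagonal operators on the space $\Hc$ of $\Gamma_c$. For $a\in\mathcal{C}_c$ write $a_L=pa|_L$ for its compression to $L$, and define
\[
\V_c(a)=V_R(c)+3\pi\left(\tau(\log a_L)-\tfrac12\tau(\log a)\right).
\]
Note that $\tau(\log a_L)=\delta(a^{1/2}|_L)$, where $a^{1/2}|_L$ is regarded as an isomorphism onto its image. By \eqref{eq:FK} and Proposition \ref{prop:det}, every deformation $w\colon c\to c'$ satisfies
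\begin{equation}\label{eq:natural}
\V_c(T_w^*aT_w)=\V_{c'}(a)\qquad\text{for all }a\in\mathcal{C}_{c'}.
\end{equation}
In particular $\V_c(T_w^*T_w)=V_R(c')$, so $\V_c$ extends the renormalized volume. Also,
\[
V_*=\inf_{\mathcal{C}_c}\V_c
\]
does not depend on $c$, and $V_*\le\inf_\T V_R$.

\begin{lem}\label{lem:convex}
For $a\in\mathcal{C}_c$ and $h$ diagonal and self-adjoint, the function $t\mapsto\V_c(a^{1/2}e^{th}a^{1/2})$ is convex on $\mathbb{R}$. Moreover
\begin{equation}\label{eq:tangent}
\V_c(a)\ge V_R(c)+3\pi\,\tau\big((q-\tfrac12)\log a\big).
\end{equation}
\end{lem}

\begin{proof}
For $b$ positive and invertible we have $\langle b^{-1}\alpha,\alpha\rangle=\sup_\xi\,(2\Re\langle\alpha,\xi\rangle-\langle b\xi,\xi\rangle)$. Restricting $\alpha$ and $\xi$ to $L$ gives $(b_L)^{-1}\le(b^{-1})_L$. Inserting this in
\[
\log a=\int_0^\infty\big((1+s)^{-1}-(a+s)^{-1}\big)\,ds
\]
gives the operator Jensen inequality $\log(a_L)\ge(\log a)_L$. Taking traces and using \eqref{eq:pq}, we obtain \eqref{eq:tangent}.

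The Jensen inequality holds for any closed invariant subspace in place of $L$. Let $p_t$ be the projection onto $e^{th/2}a^{1/2}L$, and put $\Phi(t)=\delta(e^{th/2}a^{1/2}|_L)$. By \eqref{eq:FK} we get $\Phi(t+s)-\Phi(t)\ge s\,\tau(p_th)$ for all $s$ and $t$, so $\Phi$ is convex. The remaining term $\tau(\log a^{1/2}e^{th}a^{1/2})=\tau(\log a)+t\tau(h)$ is affine.
\end{proof}

The advantage of the cone is that we can test $\V_c$ on operators that need not come from any point of $\T$. We use $(2q)^{-1}$. By Proposition \ref{prop:qf}(b), it is the arithmetic mean of the operators representing $c$ and $\sigma(c)$.

\begin{lem}\label{lem:step}
For every $c\in\T$ we have $V_*\le\Vbar(c)$ and $V_R(\sigma(c))\le V_R(c)$. If equality holds in either one, then $\sigma^2(c)=c$.
\end{lem}

\begin{proof}
Let $y=(q^{-1}-1)_L$, which is positive and invertible by Proposition \ref{prop:qf}(b). By \eqref{eq:pq} and \eqref{eq:qnorm},
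\[
\tau(y)=\tau\big(q(q^{-1}-1)\big)=\tau(1)-\tau(q)=\tau(p).
\]
So $y$ has the same trace as the identity of $L$. The compression of $(2q)^{-1}$ to $L$ is $(1+y)/2$. Propositions \ref{prop:det} and \ref{prop:qf} then give
\begin{align*}
V_*\le\V_c\big((2q)^{-1}\big)&=\Vbar(c)+3\pi\,\tau\Big(\log\frac{1+y}2\Big),\\
V_R(\sigma(c))&=V_R(c)+3\pi\,\tau(\log y).
\end{align*}
Since $\log x\le x-1$, both traces on the right are at most zero. This proves the two inequalities. Since $\tau$ is faithful, either trace vanishes only if $y=1$.

Suppose that $y=1$, and let $T=T_w$ be as in Proposition \ref{prop:qf}(b). Then $T$ is an isometry on $L$. Hence the projection at $\sigma(c)$ is $p'=TpT^*$, and its diagonal part is $q'=TqT^*$. Apply Proposition \ref{prop:qf}(b) again to get $w'\colon\sigma(c)\to\sigma^2(c)$. Then
\[
T_{w'w}^*T_{w'w}=T^*(q'^{-1}-1)T=q^{-1}-T^*T=1,
\]
and $\sigma^2(c)=c$ by Proposition \ref{prop:qf}(c).
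\end{proof}

\begin{theorem}\label{thm:acyl}
Let $M$ be acylindrical, possibly with rank-1 cusps, and let $c_0$ be its geodesic class. Then
\[
V_R(c)-V_R(c_0)\ \ge\ \tfrac12\VQ(c)\qquad\text{for all }c\in\T,
\]
with equality only for $c=c_0$. That is, $c_0$ is the unique global minimum of the corrected renormalized volume.
\end{theorem}

\begin{proof}
At $c_0$ we have $q=\frac12$. So $\VQ(c_0)=0$, and \eqref{eq:tangent} gives $V_*=V_R(c_0)$. The inequality is now Lemma \ref{lem:step}. In the case of equality, $c$ is fixed by $\sigma^2$. This map strictly decreases Teichm\"uller distances and fixes $c_0$, so $c=c_0$.
\end{proof}

Theorem \ref{thm:acyl} contains the global minimality of $V_R$ at $c_0$, because $\VQ\ge0$. It also contains the positivity of the Hessian. Indeed it gives $\operatorname{Hess}V_R\ge\frac12\operatorname{Hess}\VQ$ at $c_0$, and by the Fuchsian computation of \cite{VP15} the right side is a positive multiple of $\|\mu-d\sigma(\mu)\|_{WP}^2$.

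\section{Manifolds with essential annuli}\label{sec:annuli}

In general there is no point of $\T$ where $q=\frac12$. We replace it by a sequence that pinches the boundaries of the characteristic annuli.

\begin{prop}\label{prop:pinch}
There is a sequence $c_n\in\T$, bounded in the Weil--Petersson metric, whose operators $q_n$ satisfy $\|q_n-\frac12\|_2\to0$.
\end{prop}

We use the following known results.
\begin{enumerate}
\item[(i)] (Bers \cite{Bers}) The translation length in $\mathbb{H}^3$ of an element of $\Gamma_U$ is at most twice its translation length in the hyperbolic metric of $U$.
\item[(ii)] (Thurston \cite[Theorem 3.1]{Th}; compare \cite[Appendix]{BMNS}) For an acylindrical pared manifold, a sequence of discrete faithful representations in which the cores of the pared annuli have bounded length has a convergent subsequence, up to conjugacy.
\item[(iii)] (Finiteness theorem, see \cite{KuS}) For a finitely generated, torsion-free, non-elementary Kleinian group $\Delta$, the surface $\Omega(\Delta)/\Delta$ has finite type and area at most $4\pi|\chi(\Delta)|$.
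\item[(iv)] (Marden \cite[Theorem 8.1]{Mar}) Let $\Delta$ be geometrically finite and $\Delta'$ Kleinian. A conformal homeomorphism $\Omega(\Delta)\to\Omega(\Delta')$ that induces an isomorphism $\Delta\to\Delta'$ is the restriction of a M\"obius map.
\end{enumerate}

\begin{proof}
\emph{The sequence.} Let $(N,P)$ be the pared manifold of $M$, so that $\partial M=\partial N\setminus P$. The theory of the characteristic submanifold (see \cite{Morgan,CM}) provides finitely many disjoint essential annuli, with boundary in $\partial M$, that cut $N$ into pieces of two kinds. The first have abelian fundamental group. The second are pared manifolds $(N_j,P_j)$, each acylindrical or an interval bundle, where $P_j$ consists of $P\cap N_j$ and the copies of the cutting annuli. Let $C$ be the multicurve formed by the isotopy classes of the non-peripheral boundary curves of the annuli. Up to isotopy, the components of $\partial M\setminus C$ are those of the surfaces $\partial N_j\setminus P_j$.

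Each $(N_j,P_j)$ is uniformized, respecting orientation, by a geometrically finite group $\Delta_j$ all of whose components are round disks. For acylindrical pieces take the geodesic class, and for interval bundles take a group preserving a circle. The conformal boundaries of these groups form a finite area hyperbolic structure $c_\infty$ on $\partial M\setminus C$. Let $c_n\in\T$ converge to $c_\infty$, by letting the lengths of $C$ tend to zero with the other Fenchel--Nielsen coordinates fixed. This sequence converges in the Weil--Petersson completion \cite{Mas}, so it is bounded. Let $\rho_n$ be the holonomy representation for $c_n$, and $\Omega_n$ its region of discontinuity.

\emph{Limits of the pieces.} Fix $j$ and identify $\Delta=\Delta_j$ with $\pi_1(N_j)\subset\pi_1(N)$. A component $D$ of $\Omega(\Delta)$ corresponds to a boundary region of $\widetilde N_j\subset\widetilde N$. That region lies in one of the planes covering $\partial M$, and so it determines a component $D_n$ of $\Omega_n$.

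The assignment $D\mapsto D_n$ is equivariant, and we claim that it is injective. Each lift of a cutting annulus is a strip that separates $\widetilde N$. Its two edges lie in different planes, because the annulus is essential. If two boundary regions of $\widetilde N_j$ were in the same plane, we could join them by a path in that plane crossing each edge at most once. The path would leave $\widetilde N_j$ through one edge of a strip and would have to return through the other edge of the same strip, which is impossible.

Since $c_n\to c_\infty$, there are conformal maps $f_n\colon D\to D_n$ such that $f_n^{-1}\rho_n(\gamma)f_n\to\gamma$ for all $\gamma$ in the stabilizer of $D$. Choose them for one $D$ in each orbit. Write every other component as $\gamma D$ for one fixed $\gamma$, and use $\rho_n(\gamma)f_n\gamma^{-1}$ there. We obtain injective holomorphic maps $f_n\colon\Omega(\Delta)\to\Omega_n$ with $f_n^{-1}\rho_n(\gamma)f_n\to\gamma$ for all $\gamma\in\Delta$.

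By (i), each element that stabilizes some $D$ has bounded $\rho_n$-length. For an acylindrical piece we can therefore apply (ii). For an interval bundle the square of every element stabilizes $D$, so all traces are bounded. In both cases, after conjugating and passing to a subsequence, $\rho_n|_\Delta$ converges to a representation $\rho$, which is discrete and faithful.

The maps $f_n$ omit the fixed points of loxodromic elements, and we can choose three such points with distinct limits. By Montel's theorem we may assume that $f_n\to f$ locally uniformly, and then $f\gamma=\rho(\gamma)f$. The stabilizer of $D$ has non-elementary image under $\rho$, so $f$ is not constant on any $D$. By Hurwitz's theorem $f$ is injective. Its image is an open invariant set on which $\rho(\Delta)$ acts freely. Since loxodromic fixed points are dense in the limit set, the image lies in $\Omega(\rho(\Delta))$.

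Thus $f$ induces a holomorphic embedding $\Omega(\Delta)/\Delta\to\Omega(\rho(\Delta))/\rho(\Delta)$ between surfaces of finite type. It extends to their compactifications. No puncture is filled in, because $\rho$ is faithful. So the embedding is an isometry onto a union of components. Their area is $4\pi|\chi(\Delta)|$, and by (iii) there are no others. By (iv), $f$ is M\"obius. After one more conjugation, $f_n$ converges to the identity of $\Omega(\Delta)$.

\emph{The limit of $\kappa$.} Let $z\in D$. Choose M\"obius maps $A_n\to A$ with $A_n(f_n(z))=A(z)=\infty$, and put $K_n=A_n(\Chat\setminus D_n)$ and $K=A(\Chat\setminus D)$. The Riemann maps converge, so $\operatorname{cap}(K_n)\to\operatorname{cap}(K)$. If $D'\neq D$ is another component of $\Omega(\Delta)$, then each point of $A(D')$ lies in $A_n(D_n')\subset K_n$ for large $n$. These sets $A(D')$ have full measure in the round disk $K$. By Fatou's lemma,
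\[
\liminf\operatorname{area}(K_n)\ge\operatorname{area}(K)=\pi\operatorname{cap}(K)^2 .
\]
Hence $\kappa_{D_n}(f_n(z))\to0$. We pass to a subsequence for which this holds for all $j$.

The surfaces $c_n$ converge geometrically to $c_\infty$ and have the same area. So, given $\epsilon>0$, there are compact sets $E_j\subset\Omega(\Delta_j)$ whose images under the maps $f_n$ cover $(\partial M,c_n)$ except for area $\epsilon$, for large $n$. The $f_n$ are hyperbolic isometries and $0\le\kappa\le1$. Dominated convergence gives $\limsup_n\int_{\partial M}\kappa\,da\le\epsilon$, and we conclude by \eqref{eq:qnorm}.
\end{proof}

\begin{cor}\label{cor:inf}
$V_*=\inf_\T V_R$, and this number is finite.
\end{cor}

\begin{proof}
Fix $c\in\T$ and $a\in\mathcal{C}_c$. Join $c$ to $c_n$ by a path of Weil--Petersson length at most $d$, with $d$ independent of $n$. Lift it to a piecewise smooth path of deformations $w_t$, $0\le t\le1$, with $w_0$ the identity, and let $\nu_t$ be the infinitesimal Beltrami coefficient at time $t$. Take the polar decomposition $T_{w_t}a^{-1/2}=\theta_tb_t^{1/2}$, with $\theta_t$ unitary. By Lemma \ref{lem:m}, $\dot b_t=b_t^{1/2}\theta_t^*m_{\nu_t}\theta_tb_t^{1/2}$. So \eqref{eq:FK} gives
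\[
\frac d{dt}\|\log b_t\|_2^2=2\,\tau\big((\log b_t)\,\theta_t^*m_{\nu_t}\theta_t\big)\le2\,\|\log b_t\|_2\,\|\nu_t\|_{WP}.
\]
As $b_0=a^{-1}$, we obtain $\|\log b_1\|_2\le\|\log a\|_2+d$. The operator $a_n=\theta_1b_1^{-1}\theta_1^*\in\mathcal{C}_{c_n}$ satisfies $T_{w_1}^*a_nT_{w_1}=a$. By \eqref{eq:natural}, \eqref{eq:tangent} and Cauchy--Schwarz,
\begin{equation}\label{eq:approx}
\V_c(a)=\V_{c_n}(a_n)\ge V_R(c_n)-3\pi\,\big\|q_n-\tfrac12\big\|_2\big(\|\log a\|_2+d\big).
\end{equation}
Letting $n\to\infty$ in \eqref{eq:approx} shows that $V_*\ge\limsup V_R(c_n)\ge\inf_\T V_R$. The reverse inequality was noted after \eqref{eq:natural}. Finally, $V_R$ is Lipschitz for the Weil--Petersson metric by Lemma \ref{lem:m}, so the numbers $V_R(c_n)$ are bounded.
\end{proof}

\section{Corrected renormalized volume}\label{sec:corrected}

\begin{theorem}\label{thm:general}
Let $M$ be a geometrically finite hyperbolic 3-manifold, possibly with cusps, whose conformal boundary is non-empty and whose boundary groups are quasi-Fuchsian. Then for every $c\in\T(\partial M)$,
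\[
\Vbar(c)\ \ge\ \inf_\T V_R\qquad\text{and}\qquad V_R(\sigma(c))\ \le\ V_R(c).
\]
In particular $\inf_\T\Vbar=\inf_\T V_R$. In each inequality, equality holds if and only if $M$ is an interval bundle, or $M$ is acylindrical and $c$ is its geodesic class.
\end{theorem}

\begin{proof}
The inequalities follow from Lemma \ref{lem:step} and Corollary \ref{cor:inf}. The infima agree because $\Vbar\le V_R$.

If $M$ is an interval bundle, then the boundary cover consists of two copies of $M$ or is a double cover of $M$. So $\VQ=2V_R$, and $\Vbar\equiv0$ equals its infimum. Also $\sigma^2$ is the identity, which forces $V_R\circ\sigma=V_R$.

If $M$ is acylindrical, both equalities hold at $c_0$ by Theorem \ref{thm:acyl}. They hold nowhere else by Lemma \ref{lem:step}, since $c_0$ is the only fixed point of $\sigma^2$.

In the remaining case it suffices, by Lemma \ref{lem:step}, to show that $\sigma^2$ has no fixed point. Some loxodromic $\gamma$ preserves two components $U\ne U'$. Let $\ell(c)$ and $\ell'(c)$ be its translation lengths in their hyperbolic metrics. Then $\ell(\sigma(c))$ is the translation length of $\gamma$ in $U^*$. Since $\Omega$ has a third component, $U'$ is a proper subdomain of $U^*$. The Schwarz--Pick lemma gives $\ell(\sigma(c))<\ell'(c)$, and in the same way $\ell'(\sigma(c))<\ell(c)$. So $\sigma$ strictly decreases $\ell+\ell'$ at every point, and it has no periodic points.
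\end{proof}

Suppose that a closed hyperbolic 3-manifold $X$ is divided into $M_1$ and $M_2$ by an embedded quasi-Fuchsian surface. By \cite[Proposition 1]{VP15}, $\operatorname{vol}(X)$ is the sum of the corrected renormalized volumes of the corresponding covers. By \cite{BBB19,VP17}, $\inf V_R(M_i,\cdot)=\frac{v_3}2\|DM_i\|$, where $\|DM_i\|$ is the simplicial volume of the double and $v_3$ is the volume of the regular ideal tetrahedron. Theorem \ref{thm:general} then gives
\[
\operatorname{vol}(X)\ge\frac{v_3}2\big(\|DM_1\|+\|DM_2\|\big).
\]
This is the application for which $\Vbar$ was introduced. The inequality itself is due to Agol, Storm and Thurston \cite{AST}, whose proof uses Ricci flow.

Interval bundles show that the factor $\frac12$ in \eqref{eq:main} cannot be increased. It is also optimal among acylindrical manifolds, even locally.

\begin{prop}
Let $M$ be acylindrical with a rank-1 cusp, and let $t>\frac12$. Then $M$ has a finite cover whose geodesic class is not a local minimum of $V_R-t\,\VQ$.
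\end{prop}

\begin{proof}
The geodesic class is critical for both $V_R$ and $\VQ$. By \cite[Sections 5 and 6]{VP15}, their Hessians there are, up to a common positive factor, $\langle\mu,\mu-d\sigma(\mu)\rangle_{WP}$ and $\|\mu-d\sigma(\mu)\|_{WP}^2$. Choose $0<\lambda<1$ with $t(1+\lambda)>1$. If a unit vector has $\langle\mu,d\sigma(\mu)\rangle_{WP}=-s<-\lambda$, then the first Hessian is $1+s$ and the second is at least $(1+s)^2$. So the Hessian of $V_R-t\,\VQ$ is negative on $\mu$, and it suffices to find such a vector in a finite cover.

At the geodesic class, $d\sigma(\mu)$ is represented on $U$ by the reflection of $\mu|_{U^*}$. On $H^+$ the projection onto harmonic Beltrami differentials is $\mathcal{P}\nu(z)=\frac{12}\pi(\operatorname{Im}z)^2\int_{H^+}\nu(\xi)(\xi-\bar z)^{-4}$, see \cite{Ahl}. By M\"obius invariance,
\begin{equation}\label{eq:dsigma}
\langle\mu,d\sigma(\mu)\rangle_{WP}=\frac{12}\pi\Re\int_{z\in F}\int_{\zeta\in U(z)^*}\frac{\mu(z)\mu(\zeta)}{(z-\zeta)^4},
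\end{equation}
where $U(z)$ is the component containing $z$.

The operator $\mathcal{P}$ is a non-zero orthogonal projection on $L^2(H^+,da)$. Truncating an element of its range, we find a bounded, compactly supported $\nu$ with $\langle\nu,\mathcal{P}\nu\rangle>\lambda\|\nu\|^2$. Let $\mu_0(z)=i\nu(z)$ on $H^+$ and $\mu_0(z)=i\,\overline{\nu(\bar z)}$ on $H^-$. The rank-1 cusp gives two tangent components of $\Omega$. After a conjugation these are $\{\operatorname{Im}z>\epsilon\}$ and $\{\operatorname{Im}z<-\epsilon\}$, with $\epsilon>0$ as small as we like. For small $\epsilon$ they contain the support of $\mu_0$, and $\lambda\int_\Omega|\mu_0|^2da<2\langle\nu,\mathcal{P}\nu\rangle$.

By residual finiteness there are nested subgroups $\Gamma_n\subset\Gamma$ of finite index with trivial intersection. For large $n$ the $\Gamma_n$-translates of $\mu_0$ have disjoint supports. Their sums $\mu_n$ are uniformly bounded and converge pointwise on $\Omega$ to $\mu_0$. On the cover $\mathbb{H}^3/\Gamma_n$ we have $\|\mu_n\|_{WP}^2\le\int_\Omega|\mu_0|^2da$. Apply \eqref{eq:dsigma} to this cover, with a fundamental domain containing the support of $\mu_0$. Dominated convergence gives
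\[
\langle\mu_n,d\sigma(\mu_n)\rangle_{WP}\longrightarrow-2\langle\nu,\mathcal{P}\nu\rangle .
\]
Hence $\langle\mu_n,d\sigma(\mu_n)\rangle_{WP}<-\lambda\|\mu_n\|_{WP}^2$ for large $n$, as required.
\end{proof}

The convexity in Lemma \ref{lem:convex} is along paths in the cone $\mathcal{C}_c$, and it does not assert convexity along Weil--Petersson geodesics. We also do not know whether the corrected renormalized volume of an acylindrical manifold can have critical points other than its minimum.

\end{document}
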